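\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tx}{\widetilde{x}}
\newcommand{\ts}{\widetilde{s}}
\newcommand{\hc}{\widehat{c}}
\newcommand{\rnd}{\mathrm{round}}

\title{Minimum Cost Flow in Time Nearly Linear\\ in the Bit Length of the Input}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how the time to compute an exact minimum cost flow depends on the length of the numbers in the input. For graphs with $n$ vertices, $m$ edges, and integral capacities and costs of magnitude at most $U$, we give:
\begin{enumerate}
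\item A reduction to $O(1+\log U/\log m)$ instances with polynomially bounded data. Capacity and cost scaling use quadratically many.
\item A data structure that generates all of these instances with $\Ot(m\log U)$ bit operations in total, although consecutive instances depend on cancellations among long numbers.
\item An implementation of the whole algorithm in which one machine word holds data for many edges.
\end{enumerate}
With the solver of [Wice 2026] for polynomially bounded data, this computes a minimum cost flow in $\Ot(m\log U)$ bit operations, which is optimal up to factors polylogarithmic in the input length. On a word RAM whose words can hold an input number, we also obtain time $\Ot(\sqrt n\,(m+\log U))$, which is $\Ot(m\sqrt n)$ for every $U\le 2^m$. For comparison, [van den Brand et al.\ STOC 2022] take time $\Ot(m^{3/2-1/58}\log^2U)$, Wice's solver with scaling takes $\Ot(m\log^2U)$, and Orlin's algorithm takes $\Ot(m^2)$.
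\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

In the minimum cost flow (mincost flow) problem we are given a directed graph with capacities and costs on its edges and demands on its vertices. The task is to meet the demands within the capacities at the least total cost. An instance with $m$ edges and integers of magnitude at most $U$ takes about $m\log U$ bits to write down, so there are two parameters in which an algorithm can be fast or slow.

The dependence on $m$ has fallen quickly. Van den Brand, Gao, Jambulapati, Lee, Liu, Peng and Sidford \cite{BGJ22} obtained time $\Ot(m^{3/2-1/58}\log^2U)$ by maintaining electrical flows dynamically. Chen, Kyng, Liu, Peng, Probst Gutenberg and Sachdeva \cite{CKL22} obtained $m^{1+o(1)}\log^2U$. Wice \cite{Wic26} recently obtained $m\log^{O(1)}(mU)$, which becomes $\Ot(m\log^2U)$ under the scaling reduction used in \cite{CKL22}. The factor $\log^2U$ has survived all of these improvements, and it counts operations on numbers that are themselves $\log U$ bits long. Orlin's strongly polynomial algorithm \cite{Orl93} avoids the factor, but takes $\Ot(m^2)$ operations.

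Our main result improves the dependence on $U$ in both of the usual cost models. Throughout, $\Ot(\cdot)$ hides powers of $\log(m\log U)$, the logarithm of the input length. It does not hide powers of $\log U$.

\begin{theorem}
\label{thm:main}
Let $G$ be a directed graph with $n$ vertices and $m$ edges, with integral capacities in $[1,U]$, integral costs in $[-U,U]$, and feasible integral demands. An exact minimum cost flow can be computed with high probability within either of the following bounds.
\begin{enumerate}
\item[(a)] Time $\Ot(m\log U)$ on a RAM with $O(\log(m\log U))$-bit words, and hence $\Ot(m\log U)$ bit operations.
\item[(b)] Time $\Ot(\sqrt n\,(m+\log U))$ on a word RAM with $\Omega(\log(mU))$-bit words.
\end{enumerate}
\end{theorem}

Part (a) cannot be improved by more than the hidden factors, since the optimal flow can itself have $\Omega(m\log U)$ bits. Part (b) uses the word length assumed in \cite{Wic26}. Together, the two parts give word RAM time
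\[
\Ot\big(m\cdot\min\{\log U,\ \sqrt n\}\big)\qquad\text{for all } U\le 2^m .
\]
In this range the time stops growing with $U$ once $\log U$ passes $\sqrt n$. For instance, on sparse graphs with $m$-bit capacities and costs, the time drops from Orlin's $\Ot(m^2)$ to $\Ot(m^{3/2})$.

Both parts come from one reduction, stated as Theorem~\ref{thm:reduction}. It makes $O(1+\log U/\log m)$ calls to an arbitrary solver for polynomially bounded data, and spends $\Ot(m\log U)$ bit operations outside these calls.

The strongest statement one could hope for on the word RAM is time $\Ot(m)$ for every $U$. We do not prove this. For polynomially bounded $U$ we do not improve on \cite{Wic26}, which we use as a subroutine. Part (b) retains an additive term $\sqrt n\log U$, and it uses bitwise operations on long words, so it is not a strongly polynomial bound.

\subsection{Key Algorithmic Pieces}

\paragraph{Scaling flows and costs at the same time.}
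Our algorithm never holds a feasible flow or a feasible dual solution. For each edge it holds only an upper bound on the optimal flow and an upper bound on the optimal reduced cost. We show that one flow problem with short numbers suffices to improve one of these two bounds by a polynomial factor, on every edge simultaneously. Different edges work on different digits, and each edge uses up one digit of its flow or of its reduced cost per round. The number of rounds is therefore the sum of the two lengths, and not their product.

\paragraph{A hierarchy of truncated instances.}
The short problem of a round is made of the leading digits of certain sums of input numbers. Which sums are needed changes from round to round, and most of their digits cancel. Recomputing them would cost $m\log U$ bit operations per round. We instead store minors of the instance at $O(\log\log U)$ precisions, and rebuild each one from the next finer one at geometrically spaced intervals. The amortized cost is $\Ot(m)$ bit operations per round.

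\paragraph{Solving short problems on long words.}
Once all the work has been moved to short numbers, a word long enough for one input number has room for many edges. Every part of our algorithm is a parallel computation on a compactly stored array, and such computations run on packed words with only polylogarithmic overhead. The gain from packing cancels the number of rounds.

\subsection{Related Work}

\paragraph{Scaling.}
Capacity scaling is due to Edmonds and Karp \cite{EK72}, and bit scaling was developed by Gabow \cite{Gab85}. Ahuja, Goldberg, Orlin and Tarjan \cite{AGOT92} nest capacity scaling inside cost scaling. Nesting of this kind is the origin of the $\log^2U$ factor in \cite{CKL22}. Interior point methods need only $\log U$ halvings of the duality gap, but their linear systems have weights of range $U^{\Theta(1)}$; see \cite{DS08,LS19} and the bound $\Ot(m\log U+n^{1.5}\log^2U)$ of \cite{BLL21}. These bounds count arithmetic operations, not bit operations.

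\paragraph{Proximity and layering.}
Learning about an optimal solution from rounded data goes back to Tardos \cite{Tar85}; see also \cite{Orl93,DNV20}. Grouping the variables by magnitude, contracting the larger ones and deleting the smaller ones is the idea behind the layered least squares method of Vavasis and Ye \cite{VY96}. Our invariant, upper bounds on primal and dual variables whose product is the same on all edges, is a coarse version of the max central path of Allamigeon, Dadush, Loho, Natura and V\'egh \cite{ADL22}. The hierarchy of precisions is modeled on the gcd algorithms of Lehmer \cite{Leh38} and Sch\"onhage \cite{Sch71}.

\paragraph{Word-level parallelism.}
Running times that do not depend on the word length are known for minimum spanning trees \cite{FW94} and undirected shortest paths \cite{Tho99}. Simulating parallel machines by operations on bit vectors is classical \cite{PS76,AH97}, and we claim no novelty for Lemma~\ref{lem:pack}. What we add is a mincost flow algorithm to which it applies without loss.

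\subsection{General Notation}

We assume $m,U\ge2$ and that $G$ has no isolated vertices. ``With high probability'' means with probability $1-m^{-C}$ for any fixed constant $C$. We write $e_a$ for a standard basis vector and $\rnd(\cdot)$ for rounding to a nearest integer.

A word RAM performs arithmetic, comparisons, bitwise Boolean operations, shifts and memory accesses on $w$-bit words in unit time, and can draw a random word in unit time. A PRAM is a randomized priority CRCW PRAM whose registers and cells hold $\Ot(1)$ bits. Its input and output are bit strings, stored one bit per cell. A \emph{light computation of size $S$} is a PRAM computation with $\Ot(S)$ processors and cells that takes $\Ot(1)$ steps. It can be run sequentially in time $\Ot(S)$ on short words.

\subsection{Organization}

Section~\ref{sec:overview} sketches the three pieces, and Section~\ref{sec:prelim} collects the tools that we use. Section~\ref{sec:levels} describes one round. Section~\ref{sec:summaries} gives the data structure that supplies the rounds with their data, and Section~\ref{sec:pack} gives the simulation on long words. Section~\ref{sec:final} assembles the algorithm and proves Theorem~\ref{thm:main}.

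\section{Overview}
\label{sec:overview}

\subsection{Overview of One Round}

After a standard transformation the problem has no capacities, and an optimal flow $x^*$ and optimal reduced costs $s^*$ are nonnegative vectors with disjoint supports. It suffices to learn these supports. Fix a base $M=\Theta(m^2)$. At time $t$ each arc $a$ has a level $p_a$ with
\[
x^*_a\le M^{p_a}\qquad\text{and}\qquad s^*_a\le M^{t-p_a}.
\]
Time runs downward from $O(\log_M(mU))$. When $t=-1$, one of the two bounds on every arc is small enough to force a zero.

Consider the arcs of level $j$. Arcs of much higher level have negligible reduced cost compared with them, so we contract those. Arcs of much lower level carry negligible flow, so we delete those. On the remaining minor, only a few digits of the demands and costs matter. Solving this short problem exactly is not enough, because an arc might have zero flow and zero reduced cost in the solution, and then we would not know which bound to improve. We therefore give each arc a small reward for carrying a small amount of flow. If an arc collects its full reward, then $s^*_a$ is small. If it does not, then $x^*_a$ is small. Each arc lies in five of the minors, so one round is a single instance with $O(m)$ edges.

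\subsection{Overview of the Hierarchy}

A level drops by at most one per round. A minor that covers about $2^k$ consecutive levels, with about $2^k$ digits of data, therefore contains everything that its part of the graph will need for about $2^k$ rounds. We keep such minors for every $k$ and rebuild those of order $k$ once every $2^k$ rounds. The minors of every order are defined directly by the current levels. This is why each arc lies in only five minors of each order, and why no constant factor compounds across the orders.

\subsection{Overview of the Packed Implementation}

The interior point method of Lee and Sidford \cite{LS19} solves a short instance in $\Ot(\sqrt n)$ parallel steps on $\Ot(m)$ bits of memory. With $w$-bit words, one such step costs $\Ot(1+m/w)$ operations. There are $O(\log U)$ rounds and $w=\Omega(\log U)$, so the total is $\Ot(\sqrt n\,(m+\log U))$. The hierarchy is needed here too: touching each long number once per round would already cost $m\log U$ word operations, up to logarithmic factors.

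\section{Preliminaries}
\label{sec:prelim}

\paragraph{Cycles, cuts and forests.}
Graphs may have loops and parallel arcs. The incidence matrix $B$ is defined by $(By)_a=y_v-y_u$ for $a=(u,v)$, so $B^\top x$ is the vector of net inflows. A \emph{circulation} is a vector in $\ker B^\top$ and a \emph{tension} is a vector in the image of $B$. These two spaces are orthogonal complements.

A \emph{cycle} is a simple cycle of the underlying undirected graph together with a direction. We identify it with the circulation $\chi$ that is $+1$ on its forward arcs and $-1$ on its backward arcs. In a graph with at most $N$ arcs, every circulation $h$ has a \emph{conformal decomposition} $h=\sum_i\lambda_i\chi_i$ into at most $N$ cycles with $\lambda_i>0$, in which every nonzero entry of $\chi_i$ has the same sign as the corresponding entry of $h$.

Let $F$ be a maximal spanning forest. For $f\in F$, the \emph{fundamental cut} $\kappa_f$ is the tension $B\mathbf 1_S$, where $S$ is the component of $F-f$ containing the head of $f$. For $g\notin F$, the \emph{fundamental cycle} $\chi_g$ is the cycle in $F+g$ on which $g$ is forward. Orthogonality gives $\kappa_f(g)=-\chi_g(f)$. The fundamental cuts span the tensions and the fundamental cycles span the circulations, so for all $x$ and $s$,
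\begin{equation}
\label{eq:basis}
x-\sum_{f\in F}(\kappa_f^\top x)\,e_f\ \text{ is a circulation},\qquad
s-\sum_{g\notin F}(\chi_g^\top s)\,e_g\ \text{ is a tension}.
\end{equation}

\begin{lemma}
\label{lem:forest}
Let $F$ be a maximal spanning forest of $H$ of maximum weight for arc weights $p$. Obtain $H'$ by contracting the arcs with $p_a>\beta$ and deleting the arcs with $p_a<\alpha$, where $\alpha\le\beta$, and let $E'$ be its arc set. Then $F'=F\cap E'$ is a maximal spanning forest of $H'$, and its fundamental cuts and cycles are the restrictions to $E'$ of those of $F$. Moreover, $\kappa_f$ contains no contracted arc for $f\in F'$, and $\chi_g$ contains no deleted arc for $g\in E'\setminus F'$.
\end{lemma}

\begin{proof}
By optimality of $F$, the arcs of $\chi_g$ have weight at least $p_g$ and the arcs of $\kappa_f$ have weight at most $p_f$. This gives the last sentence. It also shows that $F$ spans every contracted component, so $F'$ is acyclic in $H'$. For $g\in E'\setminus F'$, the restriction of $\chi_g$ is a cycle of $H'$ inside $F'+g$. Hence $F'$ is maximal and this restriction is the fundamental cycle of $g$. The claim for cuts follows from $\kappa_f(g)=-\chi_g(f)$.
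\end{proof}

On a graph with $N$ arcs carrying $b$-bit integers, the following are light computations of size $Nb$: sorting, finding connected components, finding a maximum weight spanning forest, and computing all subtree sums or all root path sums in a forest. The last two are prefix sums along an Euler tour, with carry-lookahead addition; see \cite{Jaj92}. In particular, computing all the numbers $\kappa_f^\top x$ and $\chi_g^\top s$ is a light computation of size $Nb$.

\paragraph{Solvers for short numbers.}
A \emph{short instance} is a feasible mincost flow instance with at most $10n$ vertices, $O(m)$ edges, and integral data of magnitude $m^{O(1)}$. We use two known algorithms, on short instances only.

\begin{theorem}[{\cite[Theorem 2.1]{Wic26}}]
\label{thm:wice}
An optimal flow for a short instance can be computed by a Las Vegas algorithm in expected time $m\log^{O(1)}m$ on a RAM with $O(\log m)$-bit words.
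\end{theorem}

\begin{theorem}[\cite{LS19}, using the Laplacian solver of \cite{PS14}]
\label{thm:ls}
An optimal flow for a short instance can be computed with constant probability in $\Ot(\sqrt n)$ steps of a PRAM with $\Ot(m)$ processors and cells.
\end{theorem}

Lee and Sidford state their result as $\Ot(m\sqrt n)$ work and $\Ot(\sqrt n)$ depth. The bound on processors and cells is read off their algorithm. It runs $\Ot(\sqrt n)$ iterations, each made of polylogarithmically many Laplacian solves and vector operations with $\Ot(m)$ work and $\Ot(1)$ depth. Only a constant number of vectors pass from one iteration to the next. As is customary for interior point methods on polynomially bounded data, numbers are kept to polylogarithmically many bits. Theorem~\ref{thm:ls} is used only for part (b) of Theorem~\ref{thm:main}.

\paragraph{Standard form.}
Replace each input edge $e=(u,v)$ of capacity $u_e$ and cost $c_e$ by a \emph{link vertex} with supply $u_e$ and two uncapacitated arcs leaving it. One goes to $v$ and has cost $c_e$, and the other goes to $u$ and has cost $0$. Increase the demand of $u$ by $u_e$. A flow $f_e$ on $e$ corresponds to flows $f_e$ and $u_e-f_e$ on the two arcs. We obtain an equivalent problem
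\[
\min\{c^\top x:\ B^\top x=d,\ x\ge0\}
\]
on a graph $\Gamma$ with $N=2m$ arcs, in which every feasible $x$ satisfies $x\le U$.

We make the optimum unique by the usual isolation argument \cite{MVV87,DS08,GSW12}. Let $R_0\ge N^{C+1}$ and $R>NR_0$ be powers of two of size $m^{O(1)}$. Draw $\rho_a\in\{1,\dots,R_0\}$ independently and uniformly, and put $\hc=Rc+\rho$.

\begin{lemma}
\label{lem:isolate}
With probability at least $1-N^{-C}$ there is a unique optimal flow $x^*$ for the costs $\hc$. In that case $x^*$ is integral, its support is a forest, and it is optimal for $c$. Moreover, there is a vector $s^*$ such that $\hc-s^*$ is a tension, $s^*_a=0$ whenever $x^*_a>0$, and $1/N\le s^*_a\le(mU)^{O(1)}$ whenever $x^*_a=0$.
\end{lemma}

\begin{proof}
Call an arc \emph{ambiguous} if it is zero in one optimal flow and positive in another. If there are two optimal flows, the line through them meets the feasible set in a bounded segment of optimal flows, and an arc that becomes zero at an endpoint is ambiguous. Fix $\rho$ outside an arc $a$. If some optimal flow vanishes on $a$ for one value of $\rho_a$, then every optimal flow vanishes on $a$ for all larger values. So $a$ is ambiguous for at most one value, and the failure probability is at most $N/R_0$.

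Suppose that $x^*$ is unique. It is then a vertex, so it is integral with forest support. Call a cycle \emph{residual} if all its backward arcs lie in the support. By uniqueness and integrality, $\chi^\top\hc\ge1$ for every residual cycle $\chi$. Since $|\chi^\top\rho|\le NR_0<R$, this implies $\chi^\top c\ge0$, so $x^*$ is optimal for $c$.

Now lower $\hc$ by $1/N$ on all arcs outside the support. No residual cycle becomes negative, so the residual graph has shortest path potentials $y$ for the lowered costs, of magnitude $(mU)^{O(1)}$. Take $s^*=\hc-By$.
\end{proof}

From now on we condition on the event of Lemma~\ref{lem:isolate}. The vectors $x^*$ and $s^*$ are fixed, and are unknown to the algorithm. Let $M$ be the least power of two with $M\ge16N^2$.

\section{Improving All Bounds with One Short Instance}
\label{sec:levels}

\begin{definition}[Levels]
A vector $p\in\Z^N$ is \emph{valid at time $t$} if $x^*_a\le M^{p_a}$ and $s^*_a\le M^{t-p_a}$ for every arc $a$. We call $p_a$ the \emph{level} of $a$.
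\end{definition}

\begin{definition}[Windows and summaries]
\label{def:summary}
Let $p$ be valid at time $t$, and let $\alpha\le\beta$ be integers. The \emph{window} $[\alpha,\beta]$ at time $t$ is the graph $H$ obtained from $\Gamma$ by contracting the arcs of level above $\beta$, deleting the arcs of level below $\alpha$, and discarding isolated vertices. Its \emph{units} are
\[
X=M^{\alpha}\qquad\text{and}\qquad Y=M^{t-\beta}.
\]
A \emph{summary} of the window consists of $H$, with a flag on each vertex that contains an input vertex, and two integer vectors $\tx,\ts$ on the arcs of $H$. Their entries have magnitude at most $NM^{\beta-\alpha}+1$, and there must exist vectors $x',s'$ such that, in $H$,
\begin{align*}
&x'-\tx\ \text{ is a circulation}, && \|x'-x^*/X\|_\infty\le1,\\
&s'-\ts\ \text{ is a tension}, && \|s'-s^*/Y\|_\infty\le1 .
\end{align*}
\end{definition}

The algorithm knows $\tx$ and $\ts$, but not $x'$ or $s'$. The goal of this section is the following.

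\begin{theorem}[One round]
\label{thm:round}
Suppose that we are given levels that are valid at time $t$, and summaries at time $t$ of all nonempty windows $[j-2,j+2]$, $j\in\Z$. Then we can compute levels that are valid at time $t-1$, where each level stays the same or drops by one. This takes one short instance and two light computations of size $m$.
\end{theorem}

\subsection{The Problem on One Window}

Fix a summary of a window $H$ with $\beta-\alpha=4$. Put $\Theta=4N$, and consider the convex problem
\begin{equation}
\label{eq:local}
\min\Big\{\ \ts^\top z-\Theta\sum_a\min\{z_a,\Theta\}\ :\ z-\tx\text{ is a circulation in }H,\ \ -1\le z\le2M^4\ \Big\}.
\end{equation}
The vector $x'$ is feasible, because $0\le x^*/X\le M^4$ on the arcs of $H$.

\begin{lemma}
\label{lem:decide}
Let $z$ be optimal for \eqref{eq:local}, and let $a$ be an arc of $H$. If $z_a\ge\Theta$, then $s^*_a\le MY$. If $z_a<\Theta$, then $x^*_a\le MX$.
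\end{lemma}

\begin{proof}
Write $\xi=x^*/X$ and $\sigma=s^*/Y$. These vectors are nonnegative and have disjoint supports. Take a conformal decomposition of the circulation $z-x'$, and let $\lambda\chi$ be one of its terms. Then $z_b\ge x'_b+\lambda$ on the forward arcs $b$ of $\chi$, and $x'_b\ge z_b+\lambda$ on the backward arcs. For small $\epsilon>0$ the point $z-\epsilon\chi$ lies between $z$ and $x'$ in every coordinate, so it is feasible. Hence the derivative $D_\chi$ of the objective at $z$ in the direction $-\chi$ is nonnegative.

Suppose that $\lambda\ge3$. Each backward arc $b$ then has $x'_b\ge2$, so $\xi_b>0$ and $\sigma_b=0$. Since $s'-\ts$ is a tension,
\begin{equation}
\label{eq:thick}
\chi^\top\ts=\chi^\top s'\ \ge\ \chi^\top\sigma-N\ =\sum_{b\text{ forward}}\sigma_b-N .
\end{equation}

\emph{The case $z_a\ge\Theta$.} We may assume $\sigma_a>0$. Then $\xi_a=0$, so $z_a-x'_a\ge4N-1$. Thus $a$ is forward in some term with $\lambda\ge3$. Along $-\chi$, the second part of the objective grows at rate at most $N\Theta$. By \eqref{eq:thick},
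\[
0\le D_\chi\le-\sigma_a+N+N\Theta ,
\]
so $\sigma_a\le N+4N^2\le M$.

\emph{The case $z_a<\Theta$.} Suppose for a contradiction that $\xi_a>M$. Then $x'_a-z_a>M-1-4N\ge11N^2$, so $a$ is backward in some term with $\lambda>11N$. Every forward arc $b$ of this term has $z_b>11N-1>\Theta$, so lowering $z_b$ slightly does not change $\min\{z_b,\Theta\}$. Raising the backward arcs can only decrease the second part of the objective, and raising $z_a$ decreases it at rate $\Theta$. By \eqref{eq:thick}, $D_\chi\le N-\Theta<0$, a contradiction.
\end{proof}

\subsection{Combining the Windows}

\begin{lemma}
\label{lem:union}
The problems \eqref{eq:local} for all nonempty windows $[j-2,j+2]$ can be solved together with one short instance and two light computations of size $m$.
\end{lemma}

\begin{proof}
Call a vertex of a window \emph{principal} if it contains an input vertex. Any other vertex is a single link vertex of degree one or two, and its neighbors are principal. If its degree is one, conservation fixes the flow on its arc. We remove the arc and adjust the demand at the other end. If its degree is two, conservation fixes the sum of the flows on its arcs. The two arcs then act as one edge between principal vertices.

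Every remaining edge has a flow that ranges over an interval with integral endpoints. Its cost is convex and piecewise linear, with at most three pieces and with integral breakpoints and slopes. We optimize each loop on its own. For every other edge, we shift its interval to start at zero and replace it by one parallel capacitated edge per piece. Finally we discard isolated vertices and take the disjoint union over all windows. The result is feasible and has integral data of magnitude $m^{O(1)}$. It has $O(m)$ edges, because each arc lies in five windows.

It remains to count vertices. Let $\nu(i)\in[1,n]$ be the number of components containing an input vertex in the spanning subgraph of $\Gamma$ formed by the arcs of level at least $i$. This function is nondecreasing. Before any vertex is discarded, the window $[j-2,j+2]$ has $\nu(j+3)$ principal vertices, and its edges join them into $\nu(j-2)$ components. So at most $2(\nu(j+3)-\nu(j-2))$ of them meet an edge that is not a loop. The sum over $j$ telescopes to at most $10n$.

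Building the instance and translating its solution back need only sorting, prefix sums and local operations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Apply Lemma~\ref{lem:union}. For an arc $a$ of level $j$, look at the solution $z$ in the window $[j-2,j+2]$, whose units are $X=M^{j-2}$ and $Y=M^{t-j-2}$. If $z_a\ge\Theta$, then Lemma~\ref{lem:decide} gives $s^*_a\le M^{(t-1)-j}$, so level $j$ is valid for $a$ at time $t-1$. Otherwise it gives $x^*_a\le M^{j-1}$. We already know that $s^*_a\le M^{t-j}=M^{(t-1)-(j-1)}$, so level $j-1$ is valid for $a$ at time $t-1$.
\end{proof}

\section{Maintaining Summaries}
\label{sec:summaries}

Choose $T_0=O(1+\log U/\log m)$ so that $M^{T_0}$ is at least the bounds on $x^*$ and $s^*$ from Section~\ref{sec:prelim}. Giving every arc level $T_0$ is then valid at time $2T_0$. We run $T=2T_0+1$ rounds, numbered $\tau=0,\dots,T-1$, where round $\tau$ starts at time $2T_0-\tau$. Let $K$ be the least integer with $2^K\ge T$.

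\begin{theorem}[Summary maintenance]
\label{thm:maintain}
Suppose that the levels stay valid and that each level drops by at most one per round. Then the summaries required by Theorem~\ref{thm:round} can be supplied in all $T$ rounds using, for each $k=0,\dots,K$, at most $\lceil T/2^k\rceil$ light computations of size $m2^k$.
\end{theorem}

\subsection{Deriving a Summary from an Older One}

A summary describes the fixed vectors $x^*$ and $s^*$ on a fixed minor, so it remains correct after the levels have changed.

\begin{lemma}
\label{lem:refresh}
Suppose that we have a summary of the window $[\alpha,\beta]$ at time $t$, with $N_H$ arcs, and that the current time is $t'\le t$. Let $\alpha'\le\beta'$ satisfy
\begin{equation}
\label{eq:nest}
\alpha\le\alpha'-1\qquad\text{and}\qquad\beta\ge\beta'+(t-t')+1 .
\end{equation}
Then every arc of the window $[\alpha',\beta']$ at time $t'$ belongs to the old window. A summary of the new window can be obtained from the old summary and the current levels by a light computation of size $N_H(\beta-\alpha+1)$.
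\end{lemma}

\begin{proof}
Let $H$ be the old window, with units $X,Y$ and vectors $\tx,\ts$. Let $H'$ be the new window, with arc set $E'$ and units $X',Y'$. An arc that was deleted in $H$ still has level below $\alpha$. An arc that was contracted in $H$ now has level above $\beta-(t-t')>\beta'$. So $H'$ arises from $H$ by contracting the arcs of current level above $\beta'$, deleting those of current level below $\alpha'$, and discarding isolated vertices. Also, \eqref{eq:nest} gives $X\le X'/M$ and $Y\le Y'/M$.

Let $F$ be a maximal spanning forest of $H$ of maximum weight for the current levels, and put $F'=F\cap E'$. Write $\kappa_f,\chi_g$ for the fundamental cuts and cycles of $F$ in $H$, and $\kappa'_f,\chi'_g$ for those of $F'$ in $H'$. Define
\[
\tx'=\sum_{f\in F'}\rnd\Big(\frac{X}{X'}\,\kappa_f^\top\tx\Big)e_f,\qquad
\ts'=\sum_{g\in E'\setminus F'}\rnd\Big(\frac{Y}{Y'}\,\chi_g^\top\ts\Big)e_g .
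\]
The ratios of units are powers of two, and all numbers involved have $O((\beta-\alpha+1)\log m)$ bits. So this is a light computation of the stated size.

Fix $f\in F'$. Since $\kappa_f$ is orthogonal to circulations, the old summary gives
\[
|X\kappa_f^\top\tx-\kappa_f^\top x^*|\le NX\le NX'/M .
\]
By Lemma~\ref{lem:forest}, $\kappa_f$ differs from $\kappa'_f$ only on arcs of current level below $\alpha'$. On each of these, $x^*\le M^{\alpha'-1}=X'/M$. Therefore
\begin{equation}
\label{eq:errx}
\big|\tx'_f-{\kappa'_f}^\top x^*/X'\big|\le\frac12+\frac{2N}{M}\le1 .
\end{equation}
Next fix $g\in E'\setminus F'$. Since $\chi_g$ is orthogonal to tensions, $|Y\chi_g^\top\ts-\chi_g^\top s^*|\le NY\le NY'/M$. By Lemma~\ref{lem:forest}, $\chi_g$ differs from $\chi'_g$ only on arcs of current level above $\beta'$. On each of these, $s^*\le M^{t'-\beta'-1}=Y'/M$. Therefore
\begin{equation}
\label{eq:errs}
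\big|\ts'_g-{\chi'_g}^\top s^*/Y'\big|\le1 .
\end{equation}

On $E'$, consider the vectors
\[
\frac{x^*}{X'}+\tx'-\sum_{f\in F'}\frac{{\kappa'_f}^\top x^*}{X'}\,e_f
\qquad\text{and}\qquad
\frac{s^*}{Y'}+\ts'-\sum_{g\in E'\setminus F'}\frac{{\chi'_g}^\top s^*}{Y'}\,e_g .
\]
By \eqref{eq:basis}, the first differs from $\tx'$ by a circulation and the second differs from $\ts'$ by a tension. By \eqref{eq:errx} and \eqref{eq:errs}, they are within $1$ of $x^*/X'$ and $s^*/Y'$. So they are the vectors required by Definition~\ref{def:summary}. Finally, $x^*/X'$ and $s^*/Y'$ are at most $M^{\beta'-\alpha'}$ on $E'$, so the same two inequalities give the required bound on the entries of $\tx'$ and $\ts'$.
\end{proof}

\subsection{The Rebuilding Schedule}

\begin{proof}[Proof of Theorem~\ref{thm:maintain}]
For $0\le k\le K$ and $j\in\Z$, define the interval of \emph{order} $k$
\[
I_{k,j}=\big[\,j2^k-k-2,\ \ (j+2)2^k+k\,\big].
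\]
In particular $I_{0,j}=[j-2,j+2]$. The interval $I_{k,j}$ contains $2^{k+1}+2k+3\le5\cdot2^k$ integers, so every level lies in at most five intervals of each order. At the start of round $\tau$ we go through $k=K,K-1,\dots,0$. If $2^k$ divides $\tau$, we rebuild the summaries of all nonempty windows of order $k$.

Order $K$ is built only in round $0$. At that time all arcs have the same level, so each nonempty window is the whole of $\Gamma$. Choose any maximal spanning forest. The number $\kappa_f^\top x^*$ is the total demand on one side of the cut $\kappa_f$, and $\chi_g^\top s^*=\chi_g^\top\hc$. We compute these numbers exactly from the input, divide by the units, and round. Then \eqref{eq:errx} and \eqref{eq:errs} hold, and we obtain a summary as in the proof of Lemma~\ref{lem:refresh}. The input numbers have $O(2^K\log m)$ bits, so this is a light computation of size $m2^K$.

For $k<K$ we derive the summary of $I_{k,j}=[\alpha',\beta']$ from the stored summary of its parent $I_{k+1,\lfloor j/2\rfloor}=[\alpha,\beta]$. The parent was built either in the current round or $2^k$ rounds earlier. Since $j-1\le2\lfloor j/2\rfloor\le j$,
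\[
\alpha\le j2^k-k-3=\alpha'-1,\qquad
\beta\ge(j+3)2^k+k+1=\beta'+2^k+1 .
\]
So \eqref{eq:nest} holds. By Lemma~\ref{lem:refresh}, a nonempty window has a nonempty parent, and its summary can be derived from that of the parent. Each parent has two children, and the parents have at most $5N$ arcs in total. Processing them all together is thus one light computation of size $m2^k$.

Order $k$ is built $\lceil T/2^k\rceil$ times, and order $0$ is built in every round.
\end{proof}

\section{Running Parallel Computations on Long Words}
\label{sec:pack}

The following lemma is a standard simulation in the style of \cite{PS76,AH97}. We include a proof because we need its dependence on the word length.

\begin{lemma}
\label{lem:pack}
Consider a PRAM computation that takes $D$ steps with $S\le(m\log U)^{O(1)}$ processors and cells. It can be simulated on a word RAM with word length $w=\Omega(\log S)$ in time $\Ot(D(1+S/w))$, where input and output are bit strings stored $w$ bits per word.
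\end{lemma}

\begin{proof}
Assume that $S$ is a power of two. We store an array of $O(S)$ records, each of $\Ot(1)$ bits, as $\Ot(1)$ bit vectors called \emph{planes}. The $i$-th plane lists the $i$-th bit of every record. The input string and the output string are each a single plane. A bitwise operation on planes, a shift of a plane by any amount, and the generation of a random plane each take $O(1+S/w)$ time. The planes that hold the binary digits of the record indices are periodic, and each is built by $O(\log S)$ shifts.

The program has constant size and acts on registers of $\Ot(1)$ bits. So the local work of one processor in one step is a Boolean circuit of size $\Ot(1)$, the same for all processors. We evaluate it gate by gate on planes.

We can sort the records with Batcher's bitonic network \cite{Bat68}. It has $O(\log^2S)$ layers, and each layer compares record $i$ with the record whose index differs from $i$ in one fixed binary digit. Two shifts of every plane bring each record its partner. A circuit of size $\Ot(1)$, which may read the index, then decides which of the two to keep.

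To simulate the reads of a step, form one record per cell and one per request. Sort them by address, placing each cell before the requests for it. Copy each cell's value to its requests using shifts by $1,2,4,\dots$, and sort the records back to their original positions. To simulate the writes, sort in the same way, breaking ties among requests by priority. Each cell takes the value of the next record if that record is a request for it.

Hence one PRAM step costs $\Ot(1)$ operations on planes.
\end{proof}

\section{Final Runtime Bound}
\label{sec:final}

\subsection{The Reduction}

\begin{theorem}
\label{thm:reduction}
For some $T=O(1+\log U/\log m)$, a mincost flow instance as in Theorem~\ref{thm:main} can be solved with high probability using
\begin{enumerate}
\item $T$ calls to an exact solver for short instances, and
\item for each $k=0,\dots,\lceil\log_2T\rceil$, $O(T/2^k)$ light computations of size $m2^k$.
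\end{enumerate}
\end{theorem}

\begin{proof}
The algorithm is as follows.
\begin{enumerate}
\item Build $\Gamma$, draw the perturbed costs $\hc$, and give every arc level $T_0$.
\item For $\tau=0,\dots,T-1$, rebuild the summaries as in Theorem~\ref{thm:maintain}, and then update the levels as in Theorem~\ref{thm:round}.
\item Output the flow that meets the demands $d$ and is supported on $\{a:p_a\ge0\}$.
\end{enumerate}
Condition on the event of Lemma~\ref{lem:isolate}. By induction on $\tau$, using Theorems~\ref{thm:round} and~\ref{thm:maintain}, the summaries are correct and the levels are valid in every round. The final levels are valid at time $2T_0-T=-1$.

If $p_a\le-1$ at the end, then $x^*_a\le1/M$, so $x^*_a=0$ by integrality. If $p_a\ge0$, then $s^*_a\le1/M<1/N$, so $x^*_a>0$ by Lemma~\ref{lem:isolate}. Thus $\{a:p_a\ge0\}$ is exactly the support of $x^*$. It is a forest, so the last step recovers $x^*$ by subtree sums. By Lemma~\ref{lem:isolate}, $x^*$ is optimal for the original costs.

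The first and last steps are light computations of size $mT$, and we count them with $k=K$. The remaining costs are those of Theorems~\ref{thm:round} and~\ref{thm:maintain}. Since $2^K<2T$, we have $\lceil T/2^k\rceil=O(T/2^k)$ for all $k\le K$.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) Run the light computations of Theorem~\ref{thm:reduction} sequentially. They take time
\[
\sum_{k=0}^{K}O(T/2^k)\cdot\Ot(m2^k)=\Ot(mT)
\]
on short words. Solve each short instance by Theorem~\ref{thm:wice}. We stop a run after twice its expected time bound and restart, at most $O(\log(mT))$ times. With high probability all $T$ calls then finish, each in time $\Ot(m)$. The total is $\Ot(mT)=\Ot(m\log U)$.

(b) Let $w=\Omega(\log(mU))$ be the word length, so that $T=O(w)$. Packing the input into a bit string and unpacking the output take $O(m)$ time. We store the levels, and the summaries of each order, as separate packed bit strings. A light computation of size $m2^k$ then reads and writes only $\Ot(m2^k)$ bits. By Lemma~\ref{lem:pack}, the light computations take time
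\[
\sum_{k=0}^{K}O(T/2^k)\cdot\Ot\big(1+m2^k/w\big)=\Ot(T+mT/w)=\Ot(m+\log U).
\]
To solve a short instance, run $O(\log(mT))$ independent copies of the algorithm of Theorem~\ref{thm:ls}, and keep the cheapest feasible output. With high probability this is optimal in all $T$ calls. Each call is a PRAM computation with $\Ot(\sqrt n)$ steps and $\Ot(m)$ processors and cells. By Lemma~\ref{lem:pack}, all calls together take time
\[
T\cdot\Ot\big(\sqrt n\,(1+m/w)\big)=\Ot\big(\sqrt n\,(m+\log U)\big).\qedhere
\]
\end{proof}

\end{document}
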